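\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension and type in free spaces]{The Lipschitz free space of a Banach space determines its dimension and its type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz free space $\F(\R^n)$ is not isomorphic to a subspace of $\F(\R^m)$ when $n>m$. In particular, the spaces $\F(\R^n)$, $n\in\N$, are pairwise non-isomorphic. We also prove that if $\F(X)$ embeds into $\F(Y)$ and $Y$ has nontrivial type, then $X$ has every type and every cotype that $Y$ has. Hence the spaces $\F(\ell_p)$, $1\le p<\infty$, are pairwise non-isomorphic. For every $k\ge1$, the same method distinguishes the spaces $C^k([0,1]^n)$, $n\in\N$.
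\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with a basic question in the theory of Lipschitz free spaces: which properties of a Banach space $X$ can be recovered from the isomorphism class of $\F(X)$? Its simplest instance is the well-known problem of whether $\F(\R^2)$ is isomorphic to $\F(\R^3)$ (see for instance \cite{CDW16} and \cite{CCD19}).

Much of the known structure theory does not distinguish between the underlying spaces. All the spaces $\F(\R^n)$, as well as $\F(\ell_1)$, have a Schauder basis \cite{HP14}. H\'ajek and Medina \cite{HM22}, continuing \cite{HN17} and \cite{HM21}, obtained a basis for the free space over a net in an arbitrary separable infinite dimensional $\mathcal L_\infty$-space. Moreover, $\F(C(K))$ is isomorphic to $\F(c_0)$ for every infinite metrizable compact $K$ \cite{DF06}, so $\F(X)$ does not determine $X$.

There are fewer results in the opposite direction. Godefroy and Kalton \cite{GK03} showed that $\F(X)$ has the bounded approximation property exactly when $X$ does. Naor and Schechtman \cite{NS07}, adapting an argument of Kislyakov \cite{Kis75}, proved that $\F(\R^2)$ does not embed into $\F(\R)=L_1$. The space $\F(X)$ is weakly sequentially complete for superreflexive $X$ \cite{ANPP21}. Very recently, C\'uth and Kalenda \cite{CK26} proved that for separable $X$ the space $\F(X)$ is complemented in its bidual if and only if $X$ is isomorphic to a Hilbert space. Thus $\F(\ell_2)$ determines $\ell_2$ among the infinite dimensional spaces.

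Our main result (Theorem \ref{main}) says that \emph{if $\F(X)$ is isomorphic to a subspace of $\F(Y)$, then}
\begin{itemize}
\item \emph{$\dim X\le\dim Y$, if $Y$ is finite dimensional;}
\item \emph{$X$ has type $p$, if $Y$ has type $p$;}
\item \emph{$X$ has cotype $q$, if $Y$ has cotype $q$ and nontrivial type.}
\end{itemize}
This solves the problem above in all dimensions, and the theorem that $\F(\R^2)$ does not embed into $L_1$ is its first case. It also separates the spaces $\F(\ell_p)$, and it shows that $\F(X)$ embeds into $\F(\ell_2)$ only when $X$ is isomorphic to a Hilbert space.

The method applies to the classical spaces of smooth functions too. By the work of Grothendieck, Henkin \cite{Hen67} and Kislyakov \cite{Kis75}, $C^k([0,1]^n)$ is not isomorphic to a space of continuous functions on a compact set when $k\ge1$ and $n\ge2$; see the survey \cite{PW03}. To our knowledge, it has remained open whether two of these spaces can be isomorphic. In Section \ref{smooth} we prove that the number of partial derivatives of top order is an isomorphic invariant.

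The idea of the proof is the following. An embedding of $\F(\R^n)$ into $\F(Y)$ gives a Lipschitz map from $\R^n$ into $\F(Y)$, and we represent its partial derivatives by $n$ vector fields with values in $Y$. If $\dim Y<n$, these fields satisfy a linear relation at every point. Integrating by parts in the direction of this relation, we find that certain rapidly oscillating elements of $\F(\R^n)$ are mapped to a norm null sequence.

Some of the ingredients have well-known ancestors. Fourier analysis was already the tool in \cite{Kis75} and \cite{NS07}. Our measure $\nu$ plays a role similar to that of the total perimeter measure of Cheeger and Kleiner \cite{ChK10}. The localization in Step 3 is that of compensated compactness \cite{Mur78}, and Step 6 uses a change of density in the spirit of Rosenthal \cite{Ros73}.

We point out that our proof is not local. It does not decide whether the free spaces over the nets $\mathbb Z^n$, or the dual spaces $\Lip_0(\R^n)$, are pairwise non-isomorphic for $n\ge2$.

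We now collect the necessary background. All Banach spaces are real. For a pointed metric space $M$, we denote by $\Lip_0(M)$ the space of Lipschitz functions vanishing at the base point, with the norm $\|\cdot\|_{\Lip}$. The free space $\F(M)$ is the closed linear span of the evaluations $\delta_x$ in $\Lip_0(M)^*$, and $\F(M)^*=\Lip_0(M)$. A bounded sequence in $\Lip_0(M)$ converges weak$^*$ if and only if it converges pointwise. If $N\subset M$ contains the base point, then $\F(N)$ is isometrically a subspace of $\F(M)$. For any Lipschitz function $g$ and any $v\in\F(M)$, we write $\langle g,v\rangle$ for the value of $g-g(0)$ at $v$. We refer to \cite{GK03} for these facts. We will need the compact reduction theorem.

\begin{theorem}[\cite{ANPP21}]\label{tight}
Let $M$ be a complete pointed metric space and let $W\subset\F(M)$ be relatively weakly compact. For every $\eps>0$ there is a compact set $K\subset M$ containing the base point such that $W\subset\F(K)+\eps B_{\F(M)}$.
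\end{theorem}

\begin{definition}
A linear operator $U$ is a \emph{$D$-embedding} if $\|z\|\le\|Uz\|\le D\|z\|$ for all $z$. A \emph{subquotient} of a Banach space is a space isometric to a quotient of one of its closed subspaces.
\end{definition}

Let $\E$ denote the average over all choices of signs $\eps_i=\pm1$. A space has \emph{type} $p\in(1,2]$ with constant $\tau$, respectively \emph{cotype} $q\in[2,\infty)$ with constant $\kappa$, if all finite families of its vectors satisfy
$$\E\Big\|\sum\eps_ix_i\Big\|\le\tau\Big(\sum\|x_i\|^p\Big)^{1/p},\quad\text{respectively}\quad\Big(\sum\|x_i\|^q\Big)^{1/q}\le\kappa\,\E\Big\|\sum\eps_ix_i\Big\|.$$
It has \emph{nontrivial type} if it has type $p$ for some $p>1$. The following facts are standard, see \cite[Chapters 11 and 13]{DJT95}.

\begin{prop}\label{facts}
Let $Y$ be a Banach space.
\begin{enumerate}
\item If $Y$ has type $p$ with constant $\tau$, then so does every subquotient of $Y^{**}$.
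\item If $Y$ has nontrivial type and cotype $q$, then the subquotients of $Y^{**}$ have cotype $q$ with a common constant.
\item $Y$ has nontrivial type if and only if it does not contain the spaces $\ell_1^n$ uniformly.
\end{enumerate}
\end{prop}

For (2), recall that by Pisier's $K$-convexity theorem $Y^{***}$ has type $q/(q-1)$, and that the dual of a subquotient of $Y^{**}$ is a subquotient of $Y^{***}$.

\section{Embeddings between free spaces}

The proof is divided into six steps. In the first one we construct uniformly small test functions. In Steps 2 and 3 we represent the derivatives of an embedding by vector fields and prove the main estimate. In Step 4 we express this estimate in terms of a family of seminorms. The last two steps derive from it the statements on dimension, cotype and type.

Throughout Steps 1 to 3, $E$ is the space $\R^n$ with an arbitrary norm, $Y$ is a separable Banach space and $U:\F(E)\to\F(Y)$ is a $D$-embedding.

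\subsection{Step 1}

Fix $(y_l^*)\subset B_{Y^*}$ such that $\|y\|=\sup_l|y_l^*(y)|$ for all $y\in Y$, and let $Z\subset Y^*$ be the closed linear span of this sequence. Define $\pi_d:Y\to\ell_\infty^d$ by $\pi_d(y)=(y_l^*(y))_{l\le d}$. Let $\mathcal C$ be the set of all functions $\varphi\circ\pi_d$, where $d\in\N$ and $\varphi:\R^d\to\R$ is smooth and bounded together with each of its derivatives. Then $\mathcal C$ is an algebra of bounded Lipschitz functions containing the constants. The differential of $g=\varphi\circ\pi_d$ is
$$dg=\sum_{l\le d}(\partial_l\varphi\circ\pi_d)\,y_l^*\in\mathcal C\otimes Z,$$
and $\|g\|_{\Lip}=\sup_y\|dg(y)\|$.

\begin{lemma}\label{cyl}
Let $f:Y\to[-\eta,\eta]$ be $1$-Lipschitz, $v\in\F(Y)$ and $\eps>0$. Then there is a $1$-Lipschitz $g\in\mathcal C$ such that $\|g\|_\infty\le\eta$ and $|\langle f-g,v\rangle|<\eps$.
\end{lemma}
\begin{proof}
Let $(y_i)$ be dense in $Y$, and let $\varphi_{j,d}$ be the truncation to $[-\eta,\eta]$ of the function
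$$t\mapsto\min_{i\le j}\big(f(y_i)+\|t-\pi_d(y_i)\|_\infty\big),\qquad t\in\ell_\infty^d.$$
The functions $\varphi_{j,d}\circ\pi_d$ are $1$-Lipschitz, and $\lim_j\lim_d\varphi_{j,d}\circ\pi_d=f$ pointwise. Hence $|\langle f-\varphi_{j,d}\circ\pi_d,v\rangle|<\eps$ for suitable $j$ and $d$. It remains to replace $\varphi_{j,d}$ by its convolution with a sufficiently concentrated smooth probability density of compact support.
\end{proof}

\begin{lemma}\label{small}
Let $(v_k)$ be a weakly null sequence in $\F(Y)$ with $\|v_k\|>\theta>0$ for all $k$. After passing to a subsequence, there are $1$-Lipschitz functions $g_k\in\mathcal C$ such that $\|g_k\|_\infty\to0$ and $\langle g_k,v_k\rangle>\theta/4$.
\end{lemma}
\begin{proof}
By Theorem \ref{tight} there is a compact set $K\subset Y$ containing $0$ such that every $v_k$ is within $\theta/16$ of $\F(K)$. Choose $f_k\in B_{\Lip_0(Y)}$ with $\langle f_k,v_k\rangle>\theta$. Since $Y$ is separable, we may assume that $(f_k)$ converges pointwise, hence uniformly on $K$, to some $f\in B_{\Lip_0(Y)}$. The functions $f_k'=(f_k-f)/2$ are $1$-Lipschitz, and $\eta_k=\sup_K|f'_k|\to0$. As $(v_k)$ is weakly null, $\liminf\langle f'_k,v_k\rangle\ge\theta/2$.

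Let $f''_k$ be the truncation of $f'_k$ to $[-\eta_k,\eta_k]$. The difference $f'_k-f''_k$ is $2$-Lipschitz and vanishes on $K$, so $|\langle f'_k-f''_k,v_k\rangle|\le\theta/8$. Thus $\liminf\langle f''_k,v_k\rangle\ge3\theta/8$, and we finish by applying Lemma \ref{cyl} to $f''_k$.
\end{proof}

\subsection{Step 2}

Define a linear map $T:\mathcal C\to\Lip_0(E)$ by $Tg=U^*(g-g(0))$. Then $\|Tg\|_{\Lip}\le D\|g\|_{\Lip}$, and $\langle Tg,z\rangle=\langle g,Uz\rangle$ for all $z\in\F(E)$. Fix a finite set $\mathcal E$ of norm one vectors of $E$ whose absolutely convex hull contains $\frac12B_E$.

Let $I=[0,1]^n$, and let $\widehat Y$ be the closure of the canonical image of $Y$ in $\prod_{g\in\mathcal C}[-\|g\|_\infty,\|g\|_\infty]$. We regard the elements of $\mathcal C$ as continuous functions on the compact space $\widehat Y$, and we put
$$\Omega=I\times\widehat Y,\qquad\mathcal A=C^\infty(I)\otimes\mathcal C.$$
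By the Stone--Weierstrass theorem, the algebra $\mathcal A$ is dense in $C(\Omega)$. For $G=\sum_ia_i\otimes g_i\in\mathcal A$ and $e\in\mathcal E$ we define
$$d_yG=\sum_ia_i\otimes dg_i\in C(\Omega;Z),\qquad\Lambda_e(G)=\sum_i\int_Ia_i(x)\,\partial_e(Tg_i)(x)\,dx.$$
The directional derivatives exist almost everywhere, by Rademacher's theorem.

\begin{lemma}\label{fields}
There are a finite positive Radon measure $\nu$ on $\Omega$ and weak$^*$ measurable maps $b_e:\Omega\to B_{Z^*}$, $e\in\mathcal E$, such that
$$\int_\Omega\|b_e\|\,d\nu\le D\qquad\text{and}\qquad\Lambda_e(G)=\int_\Omega\langle b_e,d_yG\rangle\,d\nu\quad\text{for all }G\in\mathcal A.$$
\end{lemma}
\begin{proof}
Let $G=\sum_ia_i\otimes g_i$, and let $x\in I$ be a point at which all the functions $Tg_i$ are differentiable. Then $\sum_ia_i(x)\partial_e(Tg_i)(x)$ is the derivative at $x$, in the direction $e$, of the single function $T(G(x,\cdot))$. Its absolute value is therefore at most $D\|G(x,\cdot)\|_{\Lip}$, and so
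$$|\Lambda_e(G)|\le D\|d_yG\|_{C(\Omega;Z)}.$$
By the Hahn--Banach theorem, $d_yG\mapsto\Lambda_e(G)$ extends to a functional of norm at most $D$ on $C(\Omega;Z)$. By Singer's representation theorem, this functional is a regular $Z^*$-valued measure $\beta_e$ of total variation at most $D$. Put $\nu=\sum_{e\in\mathcal E}|\beta_e|$. Since $Z$ is separable, $\beta_e$ has a weak$^*$ measurable density $b_e$ with respect to $\nu$, and $\|b_e\|\nu=|\beta_e|$. For these two facts see \cite[Chapter 1]{CM97}.
\end{proof}

\subsection{Step 3}

This step is the core of the proof. Fix $\xi\in E^*$ with $\|\xi\|=1$. Fix also a smooth function $\chi:E\to[0,1]$, supported in the interior of $I$, with $\int\chi>1/2$. For $\lambda\in\N$ we consider the Bochner integral
$$z_\lambda=\lambda\int_I\chi(x)\sin(\lambda\xi(x))\,\delta_x\,dx\in\F(E).$$
Choose $u\in E$ with $\xi(u)=1$. For every $a\in C_c^\infty(E)$ and every Lipschitz function $f$ on $E$, integration by parts gives
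\begin{equation}\label{parts}
\begin{aligned}
\lambda\int af\sin(\lambda\xi)\,dx&=\int\partial_u(af)\cos(\lambda\xi)\,dx,\\
\lambda\int af\cos(\lambda\xi)\,dx&=-\int\partial_u(af)\sin(\lambda\xi)\,dx.
\end{aligned}
\end{equation}

\begin{lemma}\label{waves}
The sequence $(z_\lambda)$ is weakly null, and $\|z_\lambda\|>1/4$ for all large $\lambda$.
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{parts} and the Riemann--Lebesgue lemma. For the second one, the function $\lambda^{-1}\sin(\lambda\xi)$ is $1$-Lipschitz, and its value at $z_\lambda$ is $\int\chi\sin^2(\lambda\xi)\to\frac12\int\chi>\frac14$.
\end{proof}

\begin{lemma}\label{key}
Let $w_e\in\mathcal A$, $e\in\mathcal E$, satisfy $\sum_e\xi(e)w_e=1$ on $\Omega$. Let $\lambda_k\to\infty$, and let $g_k\in\mathcal C$ be $1$-Lipschitz functions with $\|g_k\|_\infty\to0$. Then
$$\limsup_k|\langle g_k,Uz_{\lambda_k}\rangle|\le\int_\Omega\Big\|\sum_{e\in\mathcal E}w_eb_e\Big\|\,d\nu.$$
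\end{lemma}
\begin{proof}
We compute in two ways the number
$$S_k=\sum_{e\in\mathcal E}\Lambda_e(G_{e,k}),\qquad G_{e,k}(x,y)=\chi(x)\cos(\lambda_k\xi(x))\,w_e(x,y)\,g_k(y).$$
By Lemma \ref{fields} and the product rule,
$$S_k=\int_\Omega\chi\cos(\lambda_k\xi)\Big(\Big\langle\sum_ew_eb_e,\,dg_k\Big\rangle+g_k\sum_e\langle b_e,d_yw_e\rangle\Big)\,d\nu.$$
Since $\|dg_k\|\le1$ on $\Omega$ and $\|g_k\|_\infty\to0$, we get
\begin{equation}\label{upper}
\limsup_k|S_k|\le\int_\Omega\Big\|\sum_ew_eb_e\Big\|\,d\nu.
\end{equation}

On the other hand, write $w_e=\sum_ia_{e,i}\otimes u_{e,i}$ (a finite sum) and put $f_{e,i,k}=T(u_{e,i}g_k)$. These functions form a bounded set in $\Lip_0(E)$. Integrating by parts in the definition of $\Lambda_e$, we obtain
$$\begin{aligned}S_k={}&\lambda_k\int_I\chi\sin(\lambda_k\xi)\sum_{e,i}\xi(e)\,a_{e,i}\,f_{e,i,k}\,dx\\&-\sum_{e,i}\int_I\partial_e(\chi a_{e,i})\,f_{e,i,k}\cos(\lambda_k\xi)\,dx.\end{aligned}$$
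By \eqref{parts}, the second line is $O(1/\lambda_k)$. For each fixed $x\in I$, the linearity of $T$ and the hypothesis on $(w_e)$ give
$$\sum_{e,i}\xi(e)\,a_{e,i}(x)\,f_{e,i,k}=T\Big(g_k\sum_e\xi(e)\,w_e(x,\cdot)\Big)=Tg_k.$$
Hence $S_k=\langle Tg_k,z_{\lambda_k}\rangle+O(1/\lambda_k)=\langle g_k,Uz_{\lambda_k}\rangle+O(1/\lambda_k)$, and the lemma follows from \eqref{upper}.
\end{proof}

We now optimize the choice of $(w_e)$. Let $H_\xi=\{c\in\R^{\mathcal E}:\sum_ec_e\xi(e)=1\}$, which is not empty because $\mathcal E$ spans $E$. Put
$$h_\xi(\omega)=\inf_{c\in H_\xi}\Big\|\sum_ec_eb_e(\omega)\Big\|,\qquad\omega\in\Omega.$$

\begin{lemma}\label{lower}
The function $h_\xi$ is bounded and measurable, and $\int_\Omega h_\xi\,d\nu\ge1/16$.
\end{lemma}
\begin{proof}
Let $(c^j)$ be a dense sequence in $H_\xi$. The bounded measurable functions $\min_{j\le J}\|\sum_ec^j_eb_e\|$ decrease to $h_\xi$ as $J\to\infty$. So, given $\eps>0$, there are $J\in\N$ and a measurable partition $A_1,\dots,A_J$ of $\Omega$ such that
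$$\sum_{j\le J}\int_{A_j}\Big\|\sum_ec_e^jb_e\Big\|\,d\nu<\int_\Omega h_\xi\,d\nu+\eps.$$
For $2\le j\le J$ approximate $\mathbf 1_{A_j}$ in $L_1(\nu)$ by a function $\psi_j\in\mathcal A$, and let $\psi_1=1-\sum_{j\ge2}\psi_j$. The functions $w_e=\sum_jc^j_e\psi_j\in\mathcal A$ satisfy $\sum_e\xi(e)w_e=1$. If the approximations are close enough, then
$$\int_\Omega\Big\|\sum_ew_eb_e\Big\|\,d\nu<\int_\Omega h_\xi\,d\nu+\eps.$$
By Lemma \ref{waves}, we may apply Lemma \ref{small} with $\theta=1/4$ to a tail of $(Uz_\lambda)$. Lemma \ref{key} then shows that the left hand side is at least $1/16$.
\end{proof}

\subsection{Step 4}

The next proposition collects everything that we will use from Steps 1 to 3. Note that a single measure serves for all the functionals $\xi$.

\begin{prop}\label{seminorms}
Let $E\ne\{0\}$ be a finite dimensional normed space and let $Y$ be a Banach space. Suppose that there is a $D$-embedding of $\F(E)$ into $\F(Y)$. Then there are a finite measure space $(\Omega,\nu)$ and seminorms $N_\omega$ on $E$, with $\omega\mapsto N_\omega(x)$ bounded and measurable for each $x\in E$, such that:
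\begin{enumerate}
\item for every $\omega$, the space $(E/\ker N_\omega,N_\omega)$ is a subquotient of $Y^{**}$;
\item $\int N_\omega(x)\,d\nu(\omega)\le32D\|x\|$ for every $x\in E$;
\item for every $\xi\in E^*\setminus\{0\}$, the function $h_\xi(\omega)=\inf\{N_\omega(x):\xi(x)=1\}$ satisfies $\int h_\xi\,d\nu\ge1/\|\xi\|$.
\end{enumerate}
\end{prop}
\begin{proof}
The range of the embedding is separable, so it lies in the free space over a separable subspace of $Y$. We may thus assume that $Y$ is separable and use the objects constructed above. Define
$$N_\omega(x)=\inf\Big\{\Big\|\sum_ec_eb_e(\omega)\Big\|:c\in\R^{\mathcal E},\ \sum_ec_ee=x\Big\}.$$
As in Lemma \ref{lower}, this is a bounded measurable function of $\omega$. The space $(E/\ker N_\omega,N_\omega)$ is isometric to the quotient of $\operatorname{span}\{b_e(\omega):e\in\mathcal E\}$ by its subspace $\{\sum_ec_eb_e(\omega):\sum_ec_ee=0\}$. Since $Z^*$ is a quotient of $Y^{**}$, we get (1).

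For $e\in\mathcal E$ we have $N_\omega(e)\le\|b_e(\omega)\|$. By Lemma \ref{fields} and the choice of $\mathcal E$, it follows that $\int N_\omega(x)\,d\nu\le2D\|x\|$ for all $x\in E$. For $\|\xi\|=1$, the function in (3) is the one estimated in Lemma \ref{lower}. Replacing $\nu$ by $16\nu$ and using homogeneity in $\xi$, we obtain (2) and (3).
\end{proof}

From now on we write $N(x)$ for the function $\omega\mapsto N_\omega(x)$. By the definition of $h_\xi$,
\begin{equation}\label{dual}
|\xi(x)|\,h_\xi\le N(x)\qquad\text{for all }x\in E,\ \xi\in E^*\setminus\{0\}.
\end{equation}

\subsection{Step 5}

In the last two steps, $X\neq\{0\}$ and $Y$ are Banach spaces and there is a $D$-embedding of $\F(X)$ into $\F(Y)$. Proposition \ref{seminorms} then applies to every nonzero finite dimensional subspace $E$ of $X$. We put $\Delta=32D$.

\begin{prop}\label{dim}
If $Y$ is finite dimensional, then $\dim X\le\dim Y$.
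\end{prop}
\begin{proof}
Otherwise, apply Proposition \ref{seminorms} to a subspace $E\subset X$ with $\dim E=\dim Y+1$. By (1), for every $\omega$ there is $x_\omega\ne0$ with $N_\omega(x_\omega)=0$. By \eqref{dual}, $h_\xi(\omega)=0$ whenever $\xi(x_\omega)\ne0$, that is, for Lebesgue almost every $\xi\in E^*$.

The function $(\xi,\omega)\mapsto h_\xi(\omega)$ is jointly measurable, because it is the infimum of $N_\omega(x)/|\xi(x)|$ over those $x$ in a fixed countable dense subset of $E$ for which $\xi(x)\ne0$. By Tonelli's theorem, $\int h_\xi\,d\nu=0$ for almost every $\xi$. This contradicts (3).
\end{proof}

\begin{prop}\label{cotype}
If $Y$ has nontrivial type and cotype $q$, then $X$ has cotype $q$.
\end{prop}
\begin{proof}
Let $\kappa$ be the constant given by Proposition \ref{facts}(2). Take nonzero $x_1,\dots,x_k\in X$ and apply Proposition \ref{seminorms} to their linear span. Using \eqref{dual} and (3) with a functional norming $x_i$, we see that $\|x_i\|\le\int N(x_i)\,d\nu$. By Minkowski's inequality, (1) and (2),
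$$\begin{aligned}\Big(\sum\|x_i\|^q\Big)^{1/q}&\le\int\Big(\sum N(x_i)^q\Big)^{1/q}d\nu\\&\le\kappa\int\E\,N\Big(\sum\eps_ix_i\Big)\,d\nu\le\kappa\Delta\,\E\Big\|\sum\eps_ix_i\Big\|.\end{aligned}$$
\end{proof}

\subsection{Step 6}

Type requires more work, since (2) controls only the first moments of the functions $N(x)$. Assume that $Y$ has type $p\in(1,2]$ with constant $\tau$. By Proposition \ref{facts}(1), the seminorms given by Proposition \ref{seminorms} satisfy
\begin{equation}\label{typeN}
\E\,N_\omega\Big(\sum\eps_ix_i\Big)\le\tau\Big(\sum N_\omega(x_i)^p\Big)^{1/p}.
\end{equation}
We first show that $X$ has some nontrivial type, and then we improve the exponent to $p$.

\begin{lemma}\label{nontrivial}
The space $X$ has nontrivial type.
\end{lemma}
\begin{proof}
If not, Proposition \ref{facts}(3) gives a constant $D'$ such that $\F(\ell_1^n)$ admits a $D'$-embedding into $\F(Y)$ for every $n$. Apply Proposition \ref{seminorms} to $E=\ell_1^n$, with unit vectors $e_1,\dots,e_n$. Put
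$$t(\omega)=\frac2n\sum_{i\le n}N_\omega(e_i),\qquad J(\omega)=\{i:N_\omega(e_i)\le t(\omega)\}.$$
Then $\#J(\omega)\ge n/2$ and $\int t\,d\nu\le64D'$. A choice of signs $\eps$ is a norm one functional on $\ell_1^n$, and its value at $\sum_{i\in J(\omega)}\eps_ie_i$ is $\#J(\omega)$. By \eqref{dual} and \eqref{typeN},
$$\E\,h_\eps(\omega)\le\frac1{\#J(\omega)}\,\E\,N_\omega\Big(\sum_{i\in J(\omega)}\eps_ie_i\Big)\le\tau\,t(\omega)\,(n/2)^{1/p-1}.$$
Integrating and using (3), we get $1\le64D'\tau(n/2)^{1/p-1}$, which is false for large $n$.
\end{proof}

\begin{lemma}\label{density}
There is a constant $L\geq1$ with the following property. Let $E\subset X$ be a nonzero finite dimensional subspace, and let $\nu$ and $h_\xi$ be given by Proposition \ref{seminorms}. Then there is a measurable function $\rho\ge0$ such that
$$\int\rho\,d\nu\le L\qquad\text{and}\qquad\int\min(h_\xi,\rho)\,d\nu\ge\frac12\quad\text{whenever }\|\xi\|=1.$$
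\end{lemma}
\begin{proof}
By Lemma \ref{nontrivial}, $X$ has some type $r>1$, with a constant $\sigma$. Put $\rho_0=0$. As long as it is possible, choose a norm one $\xi_k\in E^*$ with $\int(h_{\xi_k}-\rho_{k-1})^+d\nu>1/2$, and put $\rho_k=\max(\rho_{k-1},h_{\xi_k})$.

Let $x_i\in E$ be norm one vectors with $\xi_i(x_i)=1$. By \eqref{dual} and convexity,
$$\rho_k\le\max_{i\le k}N(x_i)\le\E\,N\Big(\sum_{i\le k}\eps_ix_i\Big).$$
Hence $k/2\le\int\rho_k\,d\nu\le\Delta\sigma k^{1/r}$. So the process stops at some $k$ which is bounded in terms of $\Delta$, $\sigma$ and $r$ only, and then $\int\rho_k\,d\nu$ is bounded in the same terms. Let $\rho=\rho_k$. For $\|\xi\|=1$ we have $\int(h_\xi-\rho)^+d\nu\le1/2$, and the conclusion follows from (3).
\end{proof}

\begin{prop}\label{type}
The space $X$ has type $p$.
\end{prop}
\begin{proof}
Let $E\subset X$ be a nonzero finite dimensional subspace, and let $\tau_E<\infty$ be its best type $p$ constant. We have to bound $\tau_E$ independently of $E$. Take $L$ and $\rho$ from Lemma \ref{density}, and define $A>0$ by $L^{1-1/p}(\Delta/A)^{1/p}=1/4$.

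Let $x_1,\dots,x_k\in E$ be nonzero vectors with $\sum\|x_i\|^p=1$, and put
$$J(\omega)=\{i:N_\omega(x_i)\le A\rho(\omega)\|x_i\|\}.$$
By (2), for every $i$ we have
\begin{equation}\label{bad}
\int_{\{\omega\,:\,i\notin J(\omega)\}}\rho\,d\nu\le\frac1{A\|x_i\|}\int N(x_i)\,d\nu\le\frac\Delta A.
\end{equation}
Fix a choice of signs, and let $\xi$ be a norm one functional norming $s=\sum\eps_ix_i$. Write $s=s'_\omega+s''_\omega$, where $s'_\omega=\sum_{i\in J(\omega)}\eps_ix_i$. Since $\|s\|=\xi(s'_\omega)+\xi(s''_\omega)$, inequality \eqref{dual} gives
$$\min(h_\xi(\omega),\rho(\omega))\,\|s\|\le N_\omega(s'_\omega)+\rho(\omega)\|s''_\omega\|.$$
We integrate with respect to $\nu$ and then average over the signs. By Lemma \ref{density}, \eqref{typeN}, H\"older's inequality and \eqref{bad},
$$\begin{aligned}\frac12\,\E\Big\|\sum\eps_ix_i\Big\|&\le\tau A\int\rho\,d\nu+\tau_E\int\Big(\sum_{i\notin J(\omega)}\|x_i\|^p\Big)^{1/p}\rho\,d\nu\\&\le\tau AL+\tau_EL^{1-1/p}(\Delta/A)^{1/p}=\tau AL+\frac{\tau_E}4.\end{aligned}$$
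Taking the supremum over all such families, we conclude that $\tau_E\le4\tau AL$.
\end{proof}

Propositions \ref{dim}, \ref{cotype} and \ref{type} together prove our main result.

\begin{theorem}[Main Theorem]\label{main}
Let $X$ and $Y$ be Banach spaces such that $\F(X)$ is isomorphic to a subspace of $\F(Y)$.
\begin{enumerate}
\item If $Y$ is finite dimensional, then $\dim X\le\dim Y$.
\item If $Y$ has type $p\in(1,2]$, then $X$ has type $p$.
\item If $Y$ has nontrivial type and cotype $q\in[2,\infty)$, then $X$ has cotype $q$.
\end{enumerate}
\end{theorem}

\begin{corollary}
$\F(\R^n)$ embeds into $\F(\R^m)$ if and only if $n\le m$. For a Banach space $X$, the space $\F(X)$ is isomorphic to $\F(\R^n)$ if and only if $\dim X=n$.
\end{corollary}

\begin{corollary}
Let $1\le p<\infty$ and $1<q<\infty$. If $\F(\ell_p)$ embeds into $\F(\ell_q)$, then $\min(q,2)\le p\le\max(q,2)$. The spaces $\F(\ell_p)$, $1\le p<\infty$, are pairwise non-isomorphic. The same statements hold for the spaces $L_p$.
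\end{corollary}
\begin{proof}
The best type of $\ell_p$ and of $L_p$ is $\min(p,2)$, and their best cotype is $\max(p,2)$. This gives the first assertion. In particular $\F(\ell_1)$ does not embed into $\F(\ell_q)$. For $p,q>1$, apply the first assertion in both directions.
\end{proof}

\begin{corollary}
$\F(X)$ embeds into $\F(\ell_2)$ if and only if $X$ is isomorphic to a closed subspace of $\ell_2$.
\end{corollary}
\begin{proof}
If $\F(X)$ embeds into $\F(\ell_2)$, then $X$ is separable and has type $2$ and cotype $2$, so Kwapie\'n's theorem \cite{Kwa72} applies. The converse is clear.
\end{proof}

\section{Spaces of smooth functions}\label{smooth}

Let $I^n=[0,1]^n$. We equip $C^k(I^n)$ with the norm $\max_{|\alpha|\le k}\|\partial^\alpha f\|_\infty$, and we denote by $d(n,k)=\binom{n+k-1}{k}$ the number of partial derivatives of order exactly $k$. The following proof is a higher order version of Steps 2, 3 and 5.

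\begin{theorem}\label{Ck}
Let $k,l,m,n\ge1$. If $C^k(I^n)$ is isomorphic to a quotient of $C^l(I^m)$, then $d(n,k)\le d(m,l)$.
\end{theorem}
\begin{proof}
Suppose that $d(n,k)>d(m,l)$ and that $Q:C^l(I^m)\to C^k(I^n)$ is a bounded linear surjection. Below, $\alpha$ runs over the multi-indices of order $k$ in $n$ variables, and $\gamma$ denotes a multi-index in $m$ variables. Put $\Omega=I^n\times I^m$, and define linear functionals on $C^\infty(I^n)\otimes C^l(I^m)$ by
$$\Lambda_\alpha(a\otimes g)=\int_{I^n}a\,\partial^\alpha(Qg)\,dx.$$
As in Lemma \ref{fields}, $|\Lambda_\alpha(G)|\le\|Q\|\max_{|\gamma|\le l}\|\partial_y^\gamma G\|_\infty$. Hence there are a finite positive Borel measure $\nu$ on $\Omega$ and bounded Borel functions $b_{\alpha,\gamma}$ such that
\begin{equation}\label{repr}
\Lambda_\alpha(G)=\sum_{|\gamma|\le l}\int_\Omega b_{\alpha,\gamma}\,\partial_y^\gamma G\,d\nu.
\end{equation}
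For $\xi\in\R^n\setminus\{0\}$ and $\omega\in\Omega$, let
$$h_\xi(\omega)=\inf\Big\{\sum_{|\gamma|=l}\Big|\sum_\alpha c_\alpha b_{\alpha,\gamma}(\omega)\Big|:\sum_\alpha c_\alpha\xi^\alpha=1\Big\}.$$
Since $d(n,k)>d(m,l)$, for every $\omega$ there is a nonzero vector $(c_\alpha)$ with $\sum_\alpha c_\alpha b_{\alpha,\gamma}(\omega)=0$ for all $|\gamma|=l$. The polynomial $\sum_\alpha c_\alpha\xi^\alpha$ vanishes only on a null set, so $h_\xi(\omega)=0$ for almost every $\xi$. As in Proposition \ref{dim}, we can therefore fix $\xi\ne0$ with $\int h_\xi\,d\nu=0$.

We extend $Q$ and $\Lambda_\alpha$ complex linearly. The functions $f_\lambda(x)=\lambda^{-k}e^{i\lambda\xi\cdot x}$, $\lambda\in\N$, are bounded in $C^k(I^n)$. So there are a constant $C$ and functions $g_\lambda$ with $Qg_\lambda=f_\lambda$ and $\|g_\lambda\|_{C^l}\le C$. By the Arzel\`a--Ascoli theorem, we can choose $(\lambda_j)$ with $\lambda_{j+1}\ge2\lambda_j$ such that $(g_{\lambda_j})$ converges in $C^{l-1}(I^m)$. The functions $u_j=g_{\lambda_j}-g_{\lambda_{j+1}}$ then satisfy $\|u_j\|_{C^l}\le2C$ and $\|u_j\|_{C^{l-1}}\to0$.

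The approximation argument of Lemma \ref{lower} gives polynomials $w_\alpha$ on $\Omega$ such that
$$\sum_\alpha\xi^\alpha w_\alpha=1\qquad\text{and}\qquad\sum_{|\gamma|=l}\int_\Omega\Big|\sum_\alpha w_\alpha b_{\alpha,\gamma}\Big|\,d\nu<\frac1{4C}.$$
With $\chi$ as in Step 3, put
$$S_j=\sum_\alpha\Lambda_\alpha\big(\chi(x)\,e^{-i\lambda_j\xi\cdot x}\,w_\alpha(x,y)\,u_j(y)\big).$$
We expand \eqref{repr} by the Leibniz rule. The terms in which fewer than $l$ derivatives fall on $u_j$ tend to zero, so $\limsup|S_j|\le1/2$.

On the other hand, let $a$ be smooth and supported in the interior of $I^n$, and let $f\in C^k(I^n)$. Integration by parts gives
$$\int a\,e^{-i\lambda\xi\cdot x}\,\partial^\alpha f\,dx=(i\lambda)^k\xi^\alpha\int a\,e^{-i\lambda\xi\cdot x}f\,dx+O\big(\lambda^{-1}\|f\|_{C^k}\big),$$
where the implied constant does not depend on $f$ or $\lambda$. Indeed, the remaining terms have the form $\lambda^r\int a_r\,e^{-i\lambda\xi\cdot x}f\,dx$, with $r<k$ and $a_r$ smooth and supported in the interior of $I^n$, and each such integral is $O(\lambda^{-k}\|f\|_{C^k})$. Writing each $w_\alpha$ as a sum of elementary tensors and using $\sum_\alpha\xi^\alpha w_\alpha=1$, exactly as in Lemma \ref{key}, we obtain
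$$\begin{aligned}S_j&=(i\lambda_j)^k\int\chi\,e^{-i\lambda_j\xi\cdot x}\,Qu_j\,dx+o(1)\\&=i^k\int\chi\,dx-i^k\Big(\frac{\lambda_j}{\lambda_{j+1}}\Big)^k\int\chi\,e^{i(\lambda_{j+1}-\lambda_j)\xi\cdot x}\,dx+o(1).\end{aligned}$$
Therefore $|S_j|\to\int\chi>1/2$, a contradiction.
\end{proof}

The number $d(n,k)$ is strictly increasing in $n$. For $n\ge2$ it is also strictly increasing in $k$.

\begin{corollary}
For every $k\ge1$, the spaces $C^k([0,1]^n)$, $n\in\N$, are pairwise non-isomorphic. For every $n\ge2$, the spaces $C^k([0,1]^n)$, $k\in\N$, are pairwise non-isomorphic.
\end{corollary}

\end{document}
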